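\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{problem}[thm]{Problem}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\rr}{\mathbf{r}}

\begin{document}

\title[Divisibility and Powers of Two]{Existential Arithmetic: Divisibility and Powers of Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study existential Presburger arithmetic extended with both the divisibility
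relation and a predicate for the powers of two. Each extension is decidable on
its own. We show that together they define multiplication. The resulting theory
is therefore undecidable, which answers a question attributed to Julia Robinson.
The same holds for every base that is not a power of an odd prime. The proof
exhibits a short formula that squares a power of two. Quadratic reciprocity shows
that this formula never gives a wrong answer. It has infinitely many solutions by
a form of Artin's primitive root conjecture. We derive that form twice, from the
extended Riemann hypothesis and, independently, from two recent theorems of
analytic number theory.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the border between decidable and undecidable existential
extensions of Presburger arithmetic. Two extensions have been investigated for a
long time.

The first one is divisibility. J.~Robinson shows in \cite{Rob} that successor and
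divisibility define multiplication when all quantifiers are allowed. Bel'tyukov
\cite{Bel} and Lipshitz \cite{Lip} prove that the \emph{existential} theory of
addition and divisibility is nevertheless decidable. Barros, Cadilhac and P\'erez
\cite{BCP} have recently shown that it is \textsc{NExpTime}-complete.

The second one is the predicate $P_2$ for the powers of two. Here the whole
first-order theory is decidable, by B\"uchi's method \cite{Buc}. With the powers
of two multiplicatively independent bases, it becomes undecidable \cite{HS},
already with two blocks of quantifiers \cite{EA}. Its existential fragment is
still decidable, as proved by Karimov et al.\ \cite{KLNOW}.

None of these works tells what happens to the existential theory when
divisibility and $P_2$ are present \emph{together}. To our knowledge this
question goes back to J.~Robinson (see Starchak \cite{Sta}) and has remained
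open. The closest undecidability results need a \emph{binary} relation. Denef
\cite{Den} and Pheidas \cite{Phe} use the relation ``$y/x$ is a power of $p$''.
Kosovskii \cite{Kos} uses, besides divisibility, a relation that bounds $y$ by a
fixed power of $x$.

A small example shows where the difficulty lies. Consider the two constraints
\[
u \mid t \qquad\text{and}\qquad u+1 \mid t+x .
\]
They say that $t\equiv ux \pmod{u(u+1)}$. For $x\le u$, the product $ux$ is thus
their least solution. To single it out we would like to add $t\le u^2$. But
divisibility constraints naturally give \emph{lower} bounds, and the predicate
$P_2$ gives no access to the exponent $n$ of $u=2^n$, so that we cannot write
$2^{2n}$.

We prove that the missing upper bound can be expressed after all. Hence
\emph{multiplication is existentially definable from addition, divisibility and
$P_2$, and the existential theory is undecidable}. The idea is to compute with
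exponents through auxiliary moduli. If $2^a\equiv 9$ and $2^b\equiv 9\cdot 2^n$
modulo $y$, then $b-a\equiv n$ modulo the order of $2$ modulo $y$. Two such
moduli allow us to double $n$ modulo a power of two. A Jacobi symbol then
certifies that this power of two is so large that the congruence is an equality.

The existence of suitable moduli requires analytic number theory. Either of the
following inputs is enough.
\begin{enumerate}[(i)]
\item The Riemann hypothesis for Dedekind zeta functions (ERH), of which a proof
is given in the recent preprint \cite[Theorem~1.1]{ERH}.
\item A bilinear estimate and a zero-free strip from the recent preprints
\cite{PD,PR}, stated below as Theorems~\ref{thm:II} and~\ref{thm:strip}.
\end{enumerate}
We use these results as stated and have not reverified their proofs. The other
results on which our proofs rely are classical.

Section~2 presents the logic and the problems. Section~3 defines multiplication
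and draws the consequences. It relies on one proposition about primes, whose
proof is the subject of Section~4. Section~5 lists some remaining questions.

\section{Divisibility and Powers Together}

In this section we fix the logic, state the two problems that we solve, and
comment on the definitions.

\begin{notation}
The set $\N$ contains $0$. The letters $p,p',\ell$ denote primes. We write $v(n)$
for the exponent of $2$ in $n$, with $v(0)=\infty$, and $\ord_p(a)$ for the
multiplicative order of $a$ modulo $p$. The \emph{index} of an odd prime $p$ is
$i(p)=(p-1)/\ord_p(2)$. For $b\ge2$, the predicate $P_b(x)$ means that $x=b^n$
for some $n\in\N$.
\end{notation}

\subsection{The Logic}

\begin{defi}\label{def:logic}
A \emph{linear term} $\alpha,\beta$ is a sum of variables and of constants in
$\N$. \emph{Formulae} are given by the grammar
\[
\varphi ::= \alpha=\beta \;\;\big|\;\; (\alpha\mid\beta) \;\;\big|\;\; P_2(\alpha)
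\;\;\big|\;\; \varphi\wedge\varphi \;\;\big|\;\; \varphi\vee\varphi
\;\;\big|\;\; \exists x\,\varphi ,
\]
and are interpreted over $\N$. A relation on $\N$ is \emph{definable} if it is
the set of tuples satisfying some formula.
\end{defi}

\subsection{Problems}

\begin{problem}\label{prob:dec}
The \emph{decision problem} asks whether a given formula without free variables
is true.
\end{problem}

\begin{problem}\label{prob:def}
The \emph{definability problem} asks for a description of the definable
relations.
\end{problem}

\subsection{Comments}

\begin{enumerate}[(1)]
\item The grammar has no negation, which only makes our results stronger. The
relations $\le$ and $<$ are definable from addition. So is the absolute
difference of two terms, which gives a meaning to $\gamma\mid\alpha-\beta$. For
$\alpha>0$, the relation $\alpha\nmid\beta$ is defined by
$\exists t\,(0<t<\alpha\wedge\alpha\mid\beta+t)$. We use these abbreviations
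freely.
\item The function $n\mapsto2^n$ is not part of the language. Exponents will
appear in our reasoning about formulae, but never as their variables.
\end{enumerate}

\section{Decision Problems}

Here is our main result.

\begin{thm}\label{thm:main}
The relation $z=xy$ is definable.
\end{thm}

We first reduce multiplication to a quadratic upper bound. We then define such a
bound, and we finally solve Problems~\ref{prob:dec} and~\ref{prob:def}.

\subsection{From Upper Bounds to Multiplication}

The next lemma is a version of Kosovskii's theorem \cite{Kos}.

\begin{lemma}\label{lem:mult}
Let $R(u,w)$ be a definable relation on positive integers such that $w\le u^2$ on
$R$ and $w/u$ is unbounded on $R$. Then $z=xy$ is definable.
\end{lemma}

\begin{proof}
We claim that $z=xy$ iff there exist $u,w,t,t'$ such that $R(u,w)$, $x\le u$,
$t+z=t'\le w$ and
\[
u\mid t,\qquad u+1\mid t+x,\qquad u+y\mid t',\qquad u+y+1\mid t'+x .
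\]
Under these conditions, $t$ and $ux$ are congruent modulo $u(u+1)$ and both are
smaller than this modulus. So $t=ux$. In the same way $t'=(u+y)x$, and thus
$z=xy$. Conversely, let $z=xy$ and choose $(u,w)\in R$ with $w/u\ge x(1+y)$. Then
$x\le w/u\le u$ and $(u+y)x\le w$, so that $t=ux$ and $t'=(u+y)x$ satisfy the
conditions.
\end{proof}

\subsection{Squaring a Power of Two}

The primes that will serve as moduli are supplied by the following proposition.
Its proof is deferred to Section~\ref{sec:indices}.

\begin{proposition}\label{prop:pairs}
There is an even integer $J\ge2$ with the following property, where $j=v(J)$. For
infinitely many $n\in\N$, there exist odd primes $p,p'$, an integer $e\ge j$ and
$\lambda,\lambda'\in\N$ such that
\begin{enumerate}[\rm(a)]
\item $v(\ord_p(2))=v(\ord_{p'}(2))=e+1$;
\item $p\equiv2\pmod 3$ and $v(p-1)\ge 2n+j+1$;
\item $2^{\lambda}\equiv3^J\pmod p$, $\;2^{\lambda'}\equiv3^J\pmod{p'}$ and
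$\lambda\equiv\lambda'+n\pmod{2^e}$.
\end{enumerate}
\end{proposition}

We fix such a $J$ and the constants $g=2^j$ and $r=3^J$. The proof from ERH gives
$J=2$, that is, $g=2$ and $r=9$.

\begin{defi}
The formula $\Sq(u,w)$ states that there exist $y,y',H,U,A,A',B,B'$ such that
$u,w,H,U,A,A',B,B'$ all satisfy $P_2$, and
\begin{align}
& H>1,\quad y'>1,\quad H+1\mid U+1,\quad y\mid U+1,\quad y'\mid U+1, \label{S1}\\
& u\mid w,\quad 2^g-1\mid H-1,\quad 3\mid y+1,\quad 2g\,w\mid y-1, \label{S2}\\
& y\mid A-r,\quad y'\mid A'-ru,\quad H-1\mid A-A', \label{S3}\\
& y\mid B-ru,\quad y'\mid B'-rw,\quad H-1\mid B-B'. \label{S4}
\end{align}
\end{defi}

All the terms are linear, because $g$ and $r$ are constants. Let us explain the
role of each line, for $u=2^n$ and $w=2^m$. Line~\eqref{S1} makes the orders of
$2$ modulo $y$, $y'$ and $H-1$ share a factor $2^e$. Lines~\eqref{S3}
and~\eqref{S4} then give $m\equiv2n\pmod{2^e}$. Line~\eqref{S2} forces $e\ge m$.
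This last point is the delicate one, and it comes from Lemma~\ref{lem:key} below.

\begin{lemma}\label{lem:orders}
Let $M,N\ge1$ and $a,a'\in\N$.
\begin{enumerate}[\rm(1)]
\item $2^M-1\mid 2^a-2^{a'}$ iff $M\mid a-a'$.
\item If $p\mid2^N+1$, then $v(\ord_p(2))=v(N)+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The order of $2$ modulo $2^M-1$ is $M$, which gives (1). In (2), the prime $p$ is
odd, so $\ord_p(2)$ divides $2N$ and does not divide $N$.
\end{proof}

The parity count in the next proof is the one used to show that strong
pseudoprimes are Euler pseudoprimes \cite{PSW}. We apply it to the base $3$,
whose powers are not available in the logic.

\begin{lemma}\label{lem:key}
Let $y\equiv5\pmod{12}$ and let $N\ge1$ satisfy $v(N)\ge j$. Suppose that
$y\mid2^N+1$ and that $2^a\equiv3^J\pmod y$ for some $a\in\N$. Then
\[
v(y-1)\le v(N)+j+1 .
\]
\end{lemma}

\begin{proof}
Let $e=v(N)$. Every prime $p\mid y$ is at least $5$, and $v(\ord_p(2))=e+1$ by
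Lemma~\ref{lem:orders}. Let $t_p=v(\ord_p(3))$. Since $3^J$ and $2^a$ have the
same order modulo $p$,
\begin{equation}\label{eq:t0}
\max(t_p-j,\,0)=\max(e+1-v(a),\,0).
\end{equation}
The right-hand side does not depend on $p$. Call it $t_0$.

The group $(\Z/p\Z)^\times$ is cyclic, so $\left(\frac3p\right)=-1$ iff
$t_p=v(p-1)$. By quadratic reciprocity, the Jacobi symbol
$\left(\frac3y\right)=\left(\frac y3\right)$ equals $-1$. Hence the number of
prime factors $p$ of $y$ with $t_p=v(p-1)$, counted with multiplicity, is odd.

For such a factor we have $t_p=v(p-1)\ge e+1>j$. Therefore $t_0>0$, and
\eqref{eq:t0} shows that $t_p$ has the same value $t=t_0+j$ for \emph{all}
$p\mid y$. So an odd number of prime factors of $y$ are congruent to $1+2^t$
modulo $2^{t+1}$, and the others are congruent to $1$. It follows that
$v(y-1)=t\le e+1+j$.
\end{proof}

\noindent\textbf{Example.} Take $J=2$. The number $y=17$ divides $2^4+1$ and
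$2^7-9$, and the bound $v(16)\le v(4)+2$ is attained. The number $y=65$ divides
$2^6+1$, but $v(64)>v(6)+2$. Accordingly, $9$ is not a power of $2$ modulo $65$.

\begin{lemma}\label{lem:sound}
If $\Sq(u,w)$ holds, then $w=u^2$.
\end{lemma}

\begin{proof}
Let $n,m,M,N,a,a',b,b'$ be the exponents of $u,w,H,U,A,A',B,B'$ respectively. By
\eqref{S1} we have $M,N\ge1$. Let $e=v(M)$. Lemma~\ref{lem:orders}(2), applied to
a prime factor of $H+1$, gives $v(N)=e$. Both $y$ and $y'$ exceed $1$ and divide
$2^N+1$. By the same lemma, the order of $2$ modulo each of them is a multiple of
$2^e$.

By \eqref{S3} and \eqref{S4}, $B\equiv Au\pmod y$ and $B'u\equiv A'w\pmod{y'}$.
Hence
\[
b-a\equiv n \quad\text{and}\quad b'-a'\equiv m-n \pmod{2^e}.
\]
By Lemma~\ref{lem:orders}(1), $M$ divides $a-a'$ and $b-b'$. As $2^e\mid M$, we
obtain
\begin{equation}\label{eq:cong}
m\equiv2n\pmod{2^e}.
\end{equation}

By \eqref{S2}, $g$ divides $M$, so $e\ge j$. Moreover $y\equiv5\pmod{12}$,
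because $4\mid 2g$. Since $2^a\equiv r\pmod y$, Lemma~\ref{lem:key} applies and
gives
\[
j+1+m=v(2gw)\le v(y-1)\le e+j+1 .
\]
Thus $m\le e$. Finally $n\le m$ since $u\mid w$, so $|m-2n|\le m<2^e$. With
\eqref{eq:cong} this yields $m=2n$.
\end{proof}

\begin{lemma}\label{lem:complete}
$\Sq(2^n,4^n)$ holds for infinitely many $n$.
\end{lemma}

\begin{proof}
Take $n,p,p',e,\lambda,\lambda'$ as in Proposition~\ref{prop:pairs}. Let $2N$ be
the least common multiple of $\ord_p(2)$ and $\ord_{p'}(2)$. We choose $y=p$,
$y'=p'$ and
\[
H=2^{2^e},\quad U=2^N,\quad A=2^{\lambda},\quad A'=2^{\lambda'+n},\quad
B=2^{\lambda+n},\quad B'=2^{\lambda'+2n}.
\]
By (a), $N$ is an odd multiple of each of $2^e$, $\ord_p(2)/2$ and
$\ord_{p'}(2)/2$. This gives \eqref{S1}. Line~\eqref{S2} follows from $e\ge j$
and (b). Lines~\eqref{S3} and~\eqref{S4} follow from (c) and
Lemma~\ref{lem:orders}(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
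By Lemmas~\ref{lem:sound} and~\ref{lem:complete}, the relation $\Sq$ satisfies
the hypotheses of Lemma~\ref{lem:mult}.
\end{proof}

\subsection{Undecidability}

\begin{cor}\label{cor:undec}
The definable relations are exactly the recursively enumerable ones. The
existential theory of $(\N;0,1,+,\mid,P_2)$ is undecidable, even for the
instances $\varphi(n)$, $n\in\N$, of one fixed formula $\varphi$.
\end{cor}

\begin{proof}
Definable relations are clearly recursively enumerable. Conversely, by the
Davis--Putnam--Robinson--Matiyasevich theorem \cite{Mat}, a recursively
enumerable relation is a projection of the solution set of an equation between
two polynomials with coefficients in $\N$. It is thus definable by
Theorem~\ref{thm:main}. For $\varphi$, take a definition of the halting set.
\end{proof}

In particular, existential B\"uchi arithmetic in base $2$, which defines $P_2$,
becomes undecidable when divisibility is added. Most other bases behave in the
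same way.

\begin{cor}\label{cor:bases}
Theorem~\ref{thm:main} and Corollary~\ref{cor:undec} remain true when $P_2$ is
replaced by $P_b$, for any $b\ge2$ that is not a power of an odd prime.
\end{cor}

\begin{proof}
If $b$ is a power of $2$, then $P_2(x)$ is equivalent to
$\exists z\,(P_b(z)\wedge x\mid z)$. Otherwise $b=b_1b_2$ with $1<b_1<b_2$
coprime. Let $R(u,w)$ state that $P_b(w)$, that $u\mid w$, that $\ell\nmid u$ for
each $\ell\mid b_1$, and that $\ell u\nmid w$ for each $\ell\mid b_2$. Then
$R=\{(b_2^n,b^n):n\in\N\}$, and the proof of Lemma~\ref{lem:mult} applies.
\end{proof}

The theorem also has a consequence in verification. A \emph{parametric
one-counter automaton} has a counter over $\N$. Its transitions add or subtract a
constant or a parameter, or test the counter for zero. It is decidable whether a
given state is reachable for some values of the parameters \cite{HKOW}.

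\begin{cor}
This problem is undecidable if some of the parameters can be required to be
powers of two.
\end{cor}

\begin{proof}
Take a sentence, rename its bound variables apart and turn them into parameters.
Replace each atom $P_2(\alpha)$ by $\alpha=z$, where $z$ is a fresh parameter
required to be a power of two. Each atom is then checked by a path that starts
and ends with an empty counter. For $\alpha=\beta$, we add $\beta$, subtract
$\alpha$ and test for zero. For $\alpha\mid\beta$, the subtraction is placed on a
loop, as in the divisibility tests of \cite{BR,HKOW}. Conjunction is translated
by concatenation and disjunction by branching.
\end{proof}

\section{Indices}\label{sec:indices}

This section proves Proposition~\ref{prop:pairs}. The residue $3^J$ is a power of
$2$ modulo a prime $p>3$ as soon as $i(p)$ divides $J$. So we look for primes of
bounded index such that $v(p-1)$ is large.

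\begin{notation}
For $k\ge3$, let $C_k$ be the set of primes $p\equiv2\pmod3$ with $v(p-1)=k$.
These are the primes of one residue class modulo $3\cdot2^{k+1}$, and their
density is $2^{-k-1}$. Lower and upper densities are understood in the sense of
Dirichlet.
\end{notation}

\begin{proposition}\label{prop:index}
There exist an even integer $J\ge2$ and $\delta>0$ such that, for every $k\ge3$,
the set $\{p\in C_k: i(p)\mid J\}$ has lower density at least $\delta2^{-k}$.
\end{proposition}

In Subsection~\ref{sub:erh} we obtain this proposition from ERH. In
Subsection~\ref{sub:logs} we deduce Proposition~\ref{prop:pairs}, which completes
the proof from input~(i). Subsections~\ref{sub:smooth} and~\ref{sub:noerh} prove
Proposition~\ref{prop:index} again, from input~(ii).

\subsection{Bounded Indices}\label{sub:erh}

As in Hooley's work \cite{Hoo}, we use the fact that $d\mid i(p)$ iff $p$ splits
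completely in $K_d=\Q(\zeta_d,2^{1/d})$, where $\zeta_d$ is a primitive $d$-th
root of unity.

\begin{lemma}\label{lem:kummer}
The primes $p\in C_k$ with $d\mid i(p)$ have natural density at most $2/d$
relative to $C_k$. If $d=\ell\ge5$ is prime, this relative density is at most
$1/(\ell(\ell-1))$.
\end{lemma}

\begin{proof}
Let $E=\Q(\zeta_{3\cdot2^{k+1}})$. The conditions prescribe the Frobenius element
of $p$ on both $E$ and $K_d$. By Chebotarev's theorem, the relative density is
$0$ or $1/[EK_d:E]$. The subfields of the real field $\Q(2^{1/d})$ are the
$\Q(2^{1/c})$ with $c\mid d$, and only those with $c\le2$ are normal. Since
$E(\zeta_d)$ is abelian over $\Q$, it follows that
$[EK_d:E(\zeta_d)]\ge d/\gcd(d,2)$. For $\ell\ge5$ we have moreover
$[E(\zeta_\ell):E]=\ell-1$.
\end{proof}

We need the following case of Lenstra's theorem.

\begin{thm}[{\cite[Sections~2--3]{Len}}]\label{thm:lenstra}
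Assume ERH. In a given residue class, the primes with $i(p)\mid2$ have a density.
It is the limit, as $z\to\infty$, of the density of the primes of that class
whose index is divisible neither by $4$ nor by any odd prime $\ell\le z$.
\end{thm}

\begin{proof}[First proof of Proposition~\ref{prop:index}]
No prime of $C_k$ has an index divisible by $3$. By Theorem~\ref{thm:lenstra} and
Lemma~\ref{lem:kummer}, the primes with $i(p)\mid2$ have density at least
\[
1-\frac12-\sum_{\ell\ge5}\frac1{\ell(\ell-1)}\ge\frac14
\]
relative to $C_k$. We can take $J=2$ and $\delta=1/8$.
\end{proof}

\subsection{Discrete Logarithms}\label{sub:logs}

We now show that the logarithm of $3^J$ takes so many values that two of them
differ by a small integer.

\begin{proof}[Proof of Proposition~\ref{prop:pairs}]
Let $J,\delta$ be given by Proposition~\ref{prop:index} and let $j=v(J)$. Fix an
integer $T>2^{j+1}(j+1)/\delta$. Let $n_0\ge1$ be arbitrary and let
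$k=2Tn_0+2j+1$.

Consider $p\in C_k$ with $i(p)\mid J$. The powers of $2$ modulo $p$ form the
subgroup of index $i(p)$, so we can choose $\lambda(p)\in\N$ with
$2^{\lambda(p)}\equiv3^J\pmod p$. The number $e(p)=v(\ord_p(2))-1$ lies between
$k-j-1$ and $k-1$. We call $(e(p),\lambda(p)\bmod2^k)$ the \emph{type} of $p$.

Let $p$ have type $(e,c)$ with $0\le c<2^k$. Then $3^J2^{-c}$ is a $2^k$-th power
modulo $p$, and $p\equiv1\pmod{2^k}$. So $p$ splits completely in
\[
\Q\bigl(\zeta_{2^k},\,(3^J2^{-c})^{1/2^k}\bigr).
\]
The prime $3$ is unramified in $\Q(\zeta_{2^k})$. In the displayed field its
ramification index is a multiple of $2^{k-j}$, the denominator of $J/2^k$. The
degree of this field is therefore at least $2^{k-1}2^{k-j}$. Hence the primes of
one type have upper density at most $2^{j+1}4^{-k}$.

By Proposition~\ref{prop:index}, at least $\delta2^{k-j-1}$ types occur. There
are $j+1$ possible values of $e$. For one of them, the set
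$\Lambda\subseteq\Z/2^k\Z$ of those $c$ for which $(e,c)$ occurs has more than
$2^k/T$ elements. The $T$ translates $\Lambda+hn_0$, $0\le h<T$, cannot be
pairwise disjoint. We thus find $p,p'$ with $e(p)=e(p')=e$ and
\[
\lambda(p)\equiv\lambda(p')+n\pmod{2^k},\qquad n_0\le n<Tn_0 .
\]
By the choice of $k$, we have $j\le e<k$ and $k\ge2n+j+1$. So (a), (b) and (c)
hold. As $n_0$ is arbitrary, there are infinitely many such $n$.
\end{proof}

\subsection{Smooth Predecessors}\label{sub:smooth}

From now on ERH is not used. The real number $x$ tends to infinity and
$L=\log x$. An integer is \emph{$z$-smooth} if it has no prime factor above $z$.
The goal of this subsection is the next lemma.

\begin{lemma}\label{lem:smooth}
For every $\eta>0$ there is $\kappa>0$ such that, for every fixed $k\ge3$, the
number $p-1$ is $x^\eta$-smooth for a proportion at least $\kappa+o(1)$ of the
primes $p\in C_k\cap(x,2x]$.
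\end{lemma}

Without the congruence conditions, this follows from the main theorem of
\cite{PD}. We take from that paper its bilinear estimate. We also take its plan
of presieving, replacing prime factors by rough ones, and averaging over the
weights $\cW$ below. The second correlation estimate used there is replaced by a
martingale argument.

\begin{notation}
Let $W=\exp(L^{0.24})$ and $V=\prod_{p\le W}(1-1/p)$. An integer is \emph{rough}
if it has no prime factor $\le W$. For fixed exponents
$0.1<a_1<\dots<a_K<0.2$, the $i$-th \emph{group} is the set of primes in
$[\exp(L^{a_i}),\exp(2L^{a_i})]$. The sum of their reciprocals is
$V_i=\log2+o(1)$, and $\omega_i(h)$ is the number of them that divide $h$. The
weight
\[
\cW(h)=\prod_{i=1}^K 2^{1-\omega_i(h)}\,\omega_i(h)/V_i
\]
is bounded in terms of $K$.
\end{notation}

The next statement is the case $q=1/2$, $v=0$ of \cite[Theorem~3.1]{PD}.

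\begin{thm}\label{thm:II}
Fix $\varepsilon,C,D>0$, and let $K$ be large enough in terms of these three
numbers, independently of the $a_i$. Let $H_1,H_2\ge x^\varepsilon$ with
$H_1H_2\asymp x$, and let $I\subseteq[H_1,2H_1]$ be an interval. Let $\beta_n$ be
supported on rough integers of $[H_2,2H_2]$, with $|\beta_n|\le L^C$. Let
$|F|\le1$ and $F(ph)=F(h)$ for every prime $p$ of the groups. Then
\[
\sum_{m\in I}\sum_n\Bigl(\one_{m\text{ prime}}-\frac{\one_{m\text{ rough}}}{V\log m}\Bigr)
\beta_n\,F(mn-1)\,\cW(mn-1)\ll xL^{-D}.
\]
The implied constant and the threshold for $x$ depend only on the fixed
parameters, including the $a_i$.
\end{thm}

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
Choose an integer $d\ge1/\eta$, and let $\sigma_1=1/(d+\frac23)$ and
$\sigma_2=1/(d+\frac13)$. Let $\cD$ be the set of products of $d$ distinct primes
of $(x^{\sigma_1},x^{\sigma_2}]$. Let $G(h)=1$ if $h$ has a divisor in $\cD$, and
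$G(h)=0$ otherwise. For $1\le h\le2x$ and $x$ large, such a divisor is unique,
because $(d+1)\sigma_1>1$. Its cofactor is at most $2x^{2\sigma_1/3}$, so
$G(h)=1$ implies that $h$ is $x^\eta$-smooth. By Mertens' theorem,
\[
\kappa_x=\sum_{q\in\cD}\frac1q\;\longrightarrow\;
\kappa=\frac{(\log(\sigma_2/\sigma_1))^d}{d!}\in(0,1).
\]
Fix $k$, on which implied constants may now depend, and let
\[
F(h)=\one_{v(h)=k,\ 3\nmid h}\,\bigl(G(h)-\kappa_x\bigr).
\]
For large $x$ we have $|F|\le1$, and $F(ph)=F(h)$ whenever $3<p\le W$. It is
enough to prove that
\begin{equation}\label{eq:goal}
\sum_{x<p\le2x}F(p-1)=o(x/L).
\end{equation}
We proceed in four steps.

\medskip\noindent\emph{First step: a sieve estimate.}
Let $\theta=\sigma_2/9$, so that $|\cD|\le x^{1-3\theta}$ and
$2\theta<\sigma_1$. Let $c\le x^{2\theta}$. The integers $n$ with $c\mid n$,
$v(n-1)=k$ and $3\nmid n-1$ form $O(1)$ classes modulo $3\cdot2^{k+1}c$, of total
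density $\rho_c$ say. This modulus is prime to each $q\in\cD$. So
$\rho_cx/q+O(1)$ of these integers lie in $(x,2x]$ and satisfy $q\mid n-1$. The
main terms cancel by the definition of $\kappa_x$, and we get
\begin{equation}\label{eq:typeI}
\sum_{x<n\le2x,\ c\mid n}F(n-1)\ll x^{1-3\theta}.
\end{equation}

Let $P^-(n)$ be the least prime factor of $n$. Let $m\le x^\theta$ and
$2\le z\le x^\theta$. The fundamental lemma of the sieve \cite[Lemma~6.3]{IK}
gives weights $|\lambda^\pm_c|\le1$, supported on $c\le x^\theta$, such that
\[
\sum_{c\mid n}\lambda_c^-\le\one_{P^-(n)>z}\le\sum_{c\mid n}\lambda_c^+,
\qquad
\sum_c\frac{\lambda_c^+-\lambda_c^-}{c}\ll\frac{\exp(-\theta L/\log z)}{\log z}.
\]
We replace $\one_{P^-(n)>z}$ by its upper bound, use $|F|\le1$ for the error and
\eqref{eq:typeI} for the resulting sum. This gives
\begin{equation}\label{eq:sieve}
\sum_{\substack{n:\ x<mn\le2x\\ P^-(n)>z}}F(mn-1)
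\ll\frac{x\exp(-\theta L/\log z)}{m\log z}+x^{1-2\theta}.
\end{equation}

\medskip\noindent\emph{Second step: exchanging prime and rough factors.}
Let $\pp(m)=\one_{m\text{ prime}}\log m$ and $\rr(m)=\one_{m\text{ rough}}/V$.
For $s\ge1$, let $\Delta_s$ be the set of tuples $(u_0,\dots,u_s)$ of positive
reals with sum $1$. We use $u_1,\dots,u_s$ as coordinates, with Lebesgue measure.
A \emph{test} is a Riemann integrable function $f$ with compact support in
$\Delta_s$. For $\gamma\in\{\pp,\rr\}^{s+1}$ and an arithmetic function $\Psi$,
let
\[
S_\gamma(f;\Psi)=\frac1{xL^s}\sum_{x<m_0\cdots m_s\le2x}\
\prod_{i=0}^s\gamma_i(m_i)\;
f\Bigl(\frac{\log m_1}L,\dots,\frac{\log m_s}L\Bigr)\Psi(m_0\cdots m_s-1).
\]
In the nonzero terms all $m_i$ exceed $x^\varepsilon$, for some $\varepsilon>0$
depending on $f$. On dyadic intervals of that size, $\pp$ and $\rr$ have mean
$1+o(1)$, by the prime number theorem and the fundamental lemma. Summing first
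over $m_0$, we obtain
\begin{equation}\label{eq:mass}
S_\gamma(f;1)\to\int f,\qquad \limsup|S_\gamma(f;F)|\le\int|f| .
\end{equation}
We claim that, for all $\gamma,\gamma'$ and all tests $f$,
\begin{equation}\label{eq:swap}
S_\gamma(f;F)-S_{\gamma'}(f;F)\to0 .
\end{equation}
By \eqref{eq:mass} we can suppose that $f$ is the indicator of a box. We can also
suppose that $\gamma$ and $\gamma'$ differ in one place.

We first prove \eqref{eq:swap} with $F\cW$ in place of $F$. Call $m$ the variable
in that place and $n$ the product of the others. Up to sign, the difference is
\[
\frac1{xL^s}\sum_{m\in I,\ x<mn\le2x}(\pp-\rr)(m)\,\beta_n\,(F\cW)(mn-1).
\]
Here $I\subseteq[x^\varepsilon,2x]$ is an interval, $\beta_n$ is supported on
rough $n\ge x^\varepsilon$, and $0\le\beta_n\le(2L)^s\tau_s(n)$, where $\tau_s$
is the $s$-fold divisor function. Let $C=s^2+s+2$ and $B=C+3$. As
$\sum_{n\le2x}\tau_s(n)^2/n\ll L^{s^2}$, the terms with $\beta_n>L^C$ contribute
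$o(1)$, and we delete them. We cut the ranges of $m$ and $n$ into intervals of
ratio $1+L^{-B}$. We discard the rectangles that meet one of the curves $mn=x$
and $mn=2x$, and we replace the factor $\log m$ in
$(\pp-\rr)(m)=\log m\cdot(\one_{m\text{ prime}}-\one_{m\text{ rough}}/(V\log m))$
by a constant on each of the others. The total error is $O(L^{C+2-B})=o(1)$.
There remain $O(L^{2B+2})$ rectangles. By Theorem~\ref{thm:II} with $D=2B+4$,
they contribute $o(1)$. The required $K$ depends only on $s$ and $\varepsilon$,
and we fix it.

We now remove $\cW$. The terms of $S_\gamma(f;1)$, divided by their sum, define a
random integer $h=m_0\cdots m_s-1$. Take finitely many groups with distinct
exponents, and let $c$ run over the products of a bounded number of distinct
primes from these groups. Then $c=x^{o(1)}$, $c$ is prime to $m_1\cdots m_s$, and
$\sum_c1/\phi(c)=O(1)$. The condition $c\mid h$ puts $m_0$ in one reduced class
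modulo $c$. We sum over $m_0$, by the Bombieri--Vinogradov theorem if
$\gamma_0=\pp$ and by the fundamental lemma if $\gamma_0=\rr$. This gives
\[
\sum_c\Bigl|\Pr(c\mid h)-\frac1{\phi(c)}\Bigr|\to0 .
\]
By the method of factorial moments, the $\omega_i(h)$ converge in law to
independent Poisson variables of mean $\log2$.

Choose $N$ disjoint lists of $K$ exponents, with weights $\cW_1,\dots,\cW_N$.
These weights are bounded, and in the limit they are independent with mean
$2^{-K/2}$. So $Y=2^{K/2}N^{-1}\sum_t\cW_t$ satisfies
\[
\limsup S_\gamma(f;|Y-1|)\ll_K N^{-1/2},
\]
and likewise for $\gamma'$. We have proved \eqref{eq:swap} with $FY$ in place of
$F$. Letting $N\to\infty$ gives \eqref{eq:swap} itself.

\medskip\noindent\emph{Third step: $S_\gamma(f;F)\to0$ for all $\gamma$ and $f$.}
By \eqref{eq:mass} and a diagonal argument on rational boxes, any sequence
$x\to\infty$ has a subsequence along which $S_\gamma(f;F)$ converges for all $s$,
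$\gamma$ and $f$. By \eqref{eq:mass} and \eqref{eq:swap}, the limit is
$\int fT_s$ for a measurable function $T_s$ on $\Delta_s$ with $|T_s|\le1$, which
does not depend on $\gamma$. We have to show that $T_s=0$ almost everywhere.

Let $f\ge0$ be a continuous test and let $0\le i\le s$. Let
$\pi_i:\Delta_{s+1}\to\Delta_s$ replace the two entries $u_i,u_{i+1}$ by their
sum. Note that $\int f\circ\pi_i=\int u_if$. Take $\gamma=(\rr,\dots,\rr)$ and
$\Psi\in\{1,F\}$. In $S_\gamma(u_if;\Psi)$, the factor $u_i$ equals
$(\log m_i)/L+O(1/L)$. We expand it with the identity
\[
\rr(m_i)\log m_i=\sum_{m_i=m\,p^a,\ p>W,\ a\ge1}\rr(m)\log p .
\]
Let $\chi$ be the indicator of the part of $\Delta_{s+1}$ where all entries are
at least $\varepsilon'>0$. Let $\gamma'\in\{\pp,\rr\}^{s+2}$ have $\pp$ in place
$i+1$ only. Isolating the terms with $a=1$ and $\chi=1$, we get
\[
S_\gamma(u_if;\Psi)=S_{\gamma'}\bigl(\chi\cdot(f\circ\pi_i);\Psi\bigr)+E(\Psi)+o(1),
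\]
where $E(\Psi)$ is a combination of values of $\Psi$ with nonnegative
coefficients. So $|E(F)|\le E(1)$, and by \eqref{eq:mass},
$E(1)\to\int(1-\chi)(f\circ\pi_i)$. Letting $\varepsilon'\to0$ gives
$\int u_ifT_s=\int(f\circ\pi_i)T_{s+1}$. Hence, almost everywhere,
\begin{equation}\label{eq:split}
u_i\,T_s(u_0,\dots,u_s)=\int_0^{u_i}T_{s+1}(u_0,\dots,u_{i-1},t,u_i-t,u_{i+1},\dots,u_s)\,dt .
\end{equation}

We now view $T_s$ as a symmetric function of $s$ points $\xi_1,\dots,\xi_s$ that
cut $[0,1]$ into successive pieces of lengths $u_0,\dots,u_s$. Summing
\eqref{eq:split} over $i$ gives
\[
T_s(\xi_1,\dots,\xi_s)=\int_0^1T_{s+1}(\xi_1,\dots,\xi_s,t)\,dt .
\]
For independent uniform $\xi_1,\xi_2,\dots$, the sequence
$T_s(\xi_1,\dots,\xi_s)$ is thus a bounded martingale. Its limit is invariant
under finite permutations of the $\xi_i$, so it is constant by the
Hewitt--Savage zero--one law. Every $T_s$ is a conditional expectation of this
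limit, so it equals the same constant almost everywhere.

To find the constant, take $s=1$, $\gamma=(\rr,\rr)$ and
$f=\one_{[\theta/2,\theta]}$. By \eqref{eq:sieve} with $z=W$,
\[
S_\gamma(f;F)\ll V^{-2}\bigl(\exp(-\theta L^{0.76})+x^{-\theta}\bigr)\to0 .
\]
So the constant is $0$.

\medskip\noindent\emph{Fourth step: primes.}
Fix $0<b<\theta$ and consider the sum of $F(n-1)$ over the $n\in(x,2x]$ with
$P^-(n)>x^b$. By \eqref{eq:sieve}, it is
$O(b^{-1}\exp(-\theta/b)\,x/L)+o(x/L)$. The integers $n$ that are not squarefree
contribute $O(x^{1-b})$. The squarefree ones with $s+1\ge2$ prime factors
contribute
\[
\frac{x}{L\,(s+1)!}\bigl(S_{(\pp,\dots,\pp)}(f_s;F)+o(1)\bigr),
\qquad f_s=\frac{\one_{\min u_i>b}}{u_0\cdots u_s}.
\]
This is $o(x/L)$ by the third step, and $s$ is bounded in terms of $b$. What is
left is the sum over primes. Letting $b\to0$ proves \eqref{eq:goal}.
\end{proof}

\subsection{Bounded Indices without ERH}\label{sub:noerh}

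When $p-1$ is $x^\eta$-smooth, so is $i(p)$. Its possible prime factors are then
small enough to be controlled by a zero-free strip.

\begin{thm}[{\cite[Theorem~1.2]{PR}}]\label{thm:strip}
Let $E$ be a cyclotomic field containing $\zeta_{12}$. No $L$-function of a
finite-order Hecke character of $E$ has a zero with real part greater than
$1-10^{-6}$.
\end{thm}

Let $\eta=10^{-6}/2$. The next lemma is a variant of
\cite[Proposition~2.2]{PR}, which is stated there for a shorter range of $\ell$.

\begin{lemma}\label{lem:split}
For every prime $\ell\ge5$ and every $x\ge4$, the number of primes $p\in(x,2x]$
with $\ell\mid i(p)$ is $O\bigl(x/(\ell^2L)+x^{1-2\eta}\log\ell\bigr)$, with an
absolute constant.
\end{lemma}

\begin{proof}
The field $K'=K_\ell(\zeta_{12})$ is abelian over $\Q(\zeta_{12\ell})$. Its zeta
function is thus a product of functions covered by Theorem~\ref{thm:strip}. It is
also abelian over $K_\ell$, so $\zeta_{K'}/\zeta_{K_\ell}$ is entire. Hence all
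zeros of $\zeta_{K_\ell}$ have real part at most $1-2\eta$.

The Galois extension $K_\ell/\Q$ has degree $\nu=\ell(\ell-1)$ and is ramified
only at $2$ and $\ell$. The logarithm of its absolute discriminant is therefore
$O(\nu\log\ell)$ \cite[Proposition~6]{Ser}. So $O(\nu\log(\ell(|t|+2)))$
nontrivial zeros have imaginary part in $[t,t+1]$ \cite[Lemma~5.4]{LO}.

Fix a smooth function $\psi\ge\one_{[1,2]}$ supported in $[1/2,3]$. Its Mellin
transform $\widehat\psi$ decays rapidly in vertical strips. The explicit formula
gives
\[
\sum_{\mathfrak p,\,a\ge1}\log \mathrm N\mathfrak p\;
\psi\Bigl(\frac{\mathrm N\mathfrak p^a}x\Bigr)
=x\widehat\psi(1)-\sum_\rho x^\rho\widehat\psi(\rho)+O(\nu)
\ll x+x^{1-2\eta}\nu\log\ell ,
\]
where $\mathfrak p$ runs over the prime ideals of $K_\ell$ and $\rho$ over the
nontrivial zeros. Each prime to be counted splits completely, and contributes at
least $\nu L$ to the left-hand side.
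\end{proof}

\begin{proof}[Second proof of Proposition~\ref{prop:index}]
Let $\kappa$ be given by Lemma~\ref{lem:smooth}. Choose integers $z\ge4$ and
$t\ge1$ with $1/z<\kappa/5$ and $2z/2^t<\kappa/5$, and let $J=(z!)^t$. These
choices do not depend on $k$.

Fix $k$ and $Z>z$. Let $p\in C_k\cap(x,2x]$ be such that $p-1$ is $x^\eta$-smooth
and $i(p)\nmid J$. One of three cases occurs. For each of them, we bound the
proportion of $C_k\cap(x,2x]$ that it concerns, up to $o(1)$.
\begin{enumerate}[$\bullet$]
\item $\ell^t\mid i(p)$ for some $\ell\le z$. By Lemma~\ref{lem:kummer}, the
proportion is at most $2z/2^t$.
\item $\ell\mid i(p)$ for some $z<\ell\le Z$. By the same lemma, it is at most
$1/z$.
\item $\ell\mid i(p)$ for some $Z<\ell\le x^\eta$. By Lemma~\ref{lem:split}, it
is $O(2^k/Z)$, which is less than $\kappa/5$ for a suitable $Z$.
\end{enumerate}
By Lemma~\ref{lem:smooth}, for all large $x$, a proportion at least $\kappa/4$ of
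$C_k\cap(x,2x]$ thus satisfies $i(p)\mid J$. We can take $\delta=\kappa/8$.
\end{proof}

\section{Conclusion}

We have shown that a unary predicate for the powers of two turns the decidable
existential theory of addition and divisibility into a theory that defines every
recursively enumerable relation. The whole increase in power comes from the
formula $\Sq$. That it only accepts squares is elementary. That it accepts
infinitely many of them depends on primes for which $2$ is almost a primitive
root and $p-1$ is divisible by a high power of two.

Three questions remain. The first concerns the bases left out by
Corollary~\ref{cor:bases}, starting with $P_3$. Lemma~\ref{lem:key} is useful
because $P_2$ can force $v(y-1)$ to be large, and we know no substitute for this
in an odd prime base. The second is how few divisibility atoms suffice. With a
single atom and an arbitrary automatic constraint, this is an open problem of
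Shallit \cite{Sha}. The third is whether Proposition~\ref{prop:pairs} has an
elementary proof.

\end{document}
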